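# Smoothness of free boundaries in long-range segregation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the free boundaries of populations forced to stay at distance one from each other. We treat the model of Caffarelli, Patrizi and Quitalo and the variational and spectral problems of Soave, Tavares, Terracini and Zilio. In every dimension $n$, the free boundary is $C^\infty$ outside its zero-density points and a set of Hausdorff dimension at most $n-\frac32$. In the plane it is $C^\infty$ outside isolated points. Examples show that zero-density points must be excluded, and that the equal-angle theorem stated for the planar model is false. The method also bounds the dimension of the singular set of optimal transport maps on any closed Riemannian manifold.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded domain, $n\ge2$, and put $m=n-1$. We consider nonnegative functions $u_1,\dots,u_K$ arising from one of three problems.

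**(I) Competition–diffusion [CPQ].** The $u_i$ are subsequential limits, as $\varepsilon\to0$, of solutions of
$$\Delta u_i^\varepsilon(X)=\frac{u_i^\varepsilon(X)}{\varepsilon^2}\sum_{j\ne i}\int_{B_1(X)}u_j^\varepsilon(Y)J(|X-Y|)\,dY\quad\text{in }\Omega,\qquad u_i^\varepsilon=f_i\quad\text{outside }\Omega .$$
We make the standing assumptions of [CPQ]. In particular, $\Omega$ is Lipschitz, $J>0$ on $[0,1)$, and the Hölder data $f_i\ge0$ have supports at mutual distance at least $1$.

**(II) Least energy [STTZ, Problem A].** The $u_i$ minimize $\sum_i\int_\Omega|\nabla u_i|^2$ among functions with given exterior data and supports at mutual distance at least $1$.

**(III) Spectral partitions [STTZ, Problem B].** Open sets $\omega_i\subset\Omega$ at mutual distance at least $1$ minimize $\Phi(\lambda_1,\dots,\lambda_K)$. Here $\lambda_i$ is the first Dirichlet eigenvalue of $\omega_i$, $\Phi\in C^1$ and $\partial_i\Phi>0$. The $u_i$ are first eigenfunctions, normalized by $\int u_i^2=\partial_i\Phi(\lambda_1,\dots,\lambda_K)$.

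Set $\lambda_i=0$ in (I) and (II). Set $s=1$ in (I), and $s=2$ in (II) and (III). Let $S_i=\{u_i>0\}\cap\Omega$, and let $A_i$ be the closed support of $u_i$, including its exterior datum. Two points $X\in A_i$, $Y\in A_j$ with $i\ne j$ and $|X-Y|=1$ are called *partners*.

We use the following facts from [CPQ, Lemma 5.5, Corollary 5.6, Theorem 7.1] and [STTZ, Theorem 1.3]:

- $u_i$ is locally Lipschitz in $\Omega$, and $-\Delta u_i=\lambda_iu_i$ in $S_i$;
- $\operatorname{dist}(A_i,A_j)\ge1$ for $i\neq j$;
- every point of $\partial S_i\cap\Omega$ has a partner.

Where all partners lie outside $\Omega$, the shape of $\partial S_i$ can be dictated by the exterior data. We therefore study
$$\mathcal F_i=\{X\in\partial S_i\cap\Omega:\ X\text{ has a partner in }\Omega\}.$$
This set contains every point of $\partial S_i$ at distance more than $1$ from $\partial\Omega$.

### Previous results

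For (I) in the plane, [CPQ, §8] obtains $C^1$ regularity away from isolated corners. In higher dimensions, Chuah and Torres [CT] prove $C^1$ regularity near points with one partner, *assuming* that the angles at all singular points stay away from the flat angle. An upper bound on the dimension of the singular set is listed as open in [Ch], which also reports examples of dimension $n-2$.

For (II) and (III), Lipschitz estimates and the exterior ball property are known [STTZ, STZ]. Regularity of the free boundary is called "a crucial open problem" in [T]. In all three problems, the free boundary condition was derived under the assumption that the free boundary is at least $C^2$.

### New results

Call $X\in\mathcal F_i$ *regular* if it has a partner $Y\in\partial S_j\cap\Omega$ such that, near $X$ and $Y$:

- $S_i,S_j$ are $C^\infty$ domains, and $u_i,u_j$ are $C^\infty$ up to the boundary with nonzero gradients;
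- each boundary point has exactly one partner;
- the partner map $X\mapsto X+\nu(X)$, with $\nu$ the outer normal, is a diffeomorphism between the two boundaries.

Regular points form a relatively open subset of $\partial S_i$. A *cusp point* is a point of $\partial S_i\cap\Omega$ at which $S_i$ has Lebesgue density zero.

**Theorem 1.** *In each of (I)–(III), for all $n\geq 2$ and $K\ge2$, the points of $\mathcal F_i$ that are neither regular nor cusp points form a set of Hausdorff dimension at most $n-\frac32$. At regular points the eigenvalues $\kappa_l$ of $-D\nu$ are less than $1$, and*
$$|\nabla u_i(X)|^s=|\nabla u_j(X+\nu(X))|^s\prod_{l=1}^{n-1}\bigl(1-\kappa_l(X)\bigr).\tag{1.1}$$
*The cusp points form a relatively closed set. On it $u_i$ vanishes to infinite order, and it carries no mass of $\Delta u_i$.*

In particular, $\mathcal H^{n-1}$-almost every point of the measure-theoretic boundary in $\mathcal F_i$ is regular.

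**Theorem 2.** *Let $n=2$, in any of (I)–(III). Suppose all partners of $X\in\partial S_i\cap\Omega$ lie in $\Omega$. Near $X$, the set $\partial S_i$ consists of two or four arcs issuing from $X$. They are $C^1$ up to $X$, and all their other points are regular. The point $X$ is regular if and only if it has exactly one partner and that partner has no other partner.*

In the plane, the *angle* at $X$ is the opening of the cone $\{Z: Z\cdot(Y-X)\le0\text{ for all partners }Y\}$.

**Theorem 3.** *Consider (I) with $K=2$.*

*(a) For $n=2$ there are data for which every limit has partners $X,Y\in\Omega$ with different angles.*

*(b) For $n\ge3$ there is a limit whose cusp points in $\mathcal F_1$ have positive $\mathcal H^{n-1}$ measure.*

Part (a) disproves [CPQ, Theorem 8.10]. The proof there assumes that the partner map is Lipschitz at a corner. We use nothing from [CPQ, §8].

**Theorem 4.** *Let $T$ be the optimal map between smooth, positive, bounded probability densities in one of these settings:*

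*(i) a closed connected Riemannian manifold of dimension $m$, with cost $c=d^2/2$;*

*(ii) bounded open sets $\mathcal X,\mathcal Y\subset\mathbb R^m$, where $\mathcal Y$ has an exterior ball at every boundary point. The cost $c$ is smooth near $\overline{\mathcal X}\times\overline{\mathcal Y}$, and on this set $\det D^2_{xy}c\ne0$ and the maps $D_xc(x,\cdot)$, $D_yc(\cdot,y)$ are injective.*

*Then $T$ is a smooth local diffeomorphism outside a relatively closed set of dimension at most $m-\frac12$.*

De Philippis and Figalli [DF] proved that this singular set has measure zero. For the Euclidean quadratic cost, the better bound $m-1$ was recently obtained in [HD]. I know of no earlier dimension bound for general costs.

I do not reach the natural conjectural bound $n-2$ in Theorem 1 when $n\geq3$. The non-Euclidean norms and nonlinear interactions also considered in [CPQ] are not treated.

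### Method

The partner relation is an optimal transport between facing boundaries, with cost $-\sqrt{1-|x-y|^2}$. Its densities are normal derivatives on the unknown boundaries, and are not known to be continuous or positive. So [DF] does not apply directly.

Section 2 shows that the densities are asymptotically constant down to any scale at which the normals obey a Hölder bound. Section 3 shows that, outside a set of codimension $\frac12$, the sections of a semiconvex function are not too small. Section 4 proves regularity at the remaining points, improving the densities and the geometry together.

The use of section volumes follows ideas of Caffarelli and Mooney (see [F, M]), and the iteration is modelled on [DF]. The logarithmic Laplace transform is used as in Klartag [K].

## 2. The transport structure

Write $u=\sum u_i$, and $\lambda=\lambda_i$ on $S_i$. Since $u\ge0$ solves $\Delta u+\lambda u=0$ where it is positive,
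$$\sigma=\Delta u+\lambda u$$
is a nonnegative measure in $\Omega$, carried by the free boundaries. Testing with a cutoff gives, locally uniformly at free boundary points,
$$\sigma(B_r(X))\le Cr^{n-2}\sup_{B_{2r}(X)}u\le Cr^m.\tag{2.1}$$

Let $C_i=\bigcup_{j\neq i}A_j$ and $d_i=\operatorname{dist}(\cdot,C_i)$. We have $d_i>1$ on $S_i$ and $d_i=1$ on $\partial S_i\cap\Omega$. Hence $S_i$ is a union of components of $\Omega\cap\{d_i>1\}$. Limits of pairs of partners are again partners. We write $X=(x,X_n)$ and $Y=(y,Y_n)$.

**Lemma 2.1.** *Let $X_0\in\partial S_i\cap\Omega$.*

*(a) Suppose some unit vector $e$ satisfies $(Y-X_0)\cdot e>0$ for all partners $Y$. In coordinates with $e=e_n$, we have $S_i=\{X_n<f(x)\}$ near $X_0$, with $f$ Lipschitz and semiconcave.*

*(b) Otherwise $X_0$ is a cusp point, and $\sup_{B_r(X_0)}u+\sigma(B_r(X_0))=O(r^N)$ for every $N$.*

*Proof.* (a) Let $C'$ be a small compact neighbourhood in $C_i$ of the set of partners. Near $X_0$, the condition $d_i>1$ is equivalent to
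$$X_n<f(x):=\min_{Y\in C'}\Bigl(Y_n-\sqrt{1-|x-y|^2}\Bigr).\tag{2.2}$$
This is a minimum of uniformly smooth functions. Its subgraph in a small cylinder is connected, so it coincides with $S_i$ there.

(b) The cone $\{Z:Z\cdot(Y-X_0)\le0\text{ for all partners }Y\}$ has empty interior. Since $S_i$ avoids the balls $B_1(Y)$, it has density zero at $X_0$. The local maximum principle gives
$$\sup_{B_r}u\le Cr^{-n}\int_{B_{2r}}u\le o(1)\sup_{B_{2r}}u .$$
Iterate this and use (2.1). ∎

We call the points in (a) *graph points*. They have positive lower density and form a relatively open set. By (b) and a covering argument, $\sigma$ vanishes on the cusp set. This proves the assertions about cusp points in Theorem 1.

**Lemma 2.2.** *Let $\Omega'\Subset\Omega$ be open. There is a finite symmetric measure $\Pi\geq0$ on the set of pairs of partners whose marginal $\mathfrak m$ has the following properties in $\Omega'$. In (I), $\mathfrak m=\sigma$. In (II) and (III), $\mathfrak m\le C\sigma$, and for $\xi\in C_c^\infty(\Omega';\mathbb R^n)$,*
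$$\mathcal S(\xi):=\int 2\nabla u\cdot D\xi\,\nabla u-(|\nabla u|^2-\lambda u^2)\operatorname{div}\xi=\int\xi(X)\cdot(Y-X)\,d\Pi.\tag{2.3}$$

*Proof for (I).* On the open set $(\Omega\times\mathbb R^n)\cup(\mathbb R^n\times\Omega)$ define, for $i\ne j$,
$$\Pi_{ij}^\varepsilon=\varepsilon^{-2}u_i^\varepsilon(X)u_j^\varepsilon(Y)J(|X-Y|)\mathbf 1_{\{|X-Y|<1\}}\,dX\,dY .$$
Their sum is symmetric and has marginal $\sum_i\Delta u_i^\varepsilon$ in $\Omega$. The $u_i^\varepsilon$ are uniformly bounded, so these measures are locally bounded. Pass to weak limits $\Pi_{ij}$. Their sum has marginal $\sigma$ in $\Omega$.

Away from $\operatorname{supp}f_j$, the function $u^\varepsilon_j$, extended by zero, is subharmonic, and
$$\text{the second marginal of }\Pi^\varepsilon_{ij}\text{ is at most }\Delta u_j^\varepsilon .\tag{2.4}$$
Outside $A_j$ we have $u_j^\varepsilon\to0$ in $L^1_{\rm loc}$. By (2.4) and symmetry, $\Pi_{ij}$ is carried by $(A_i\times A_j)\cap\{|X-Y|\le1\}$, hence by partners. Restrict $\sum\Pi_{ij}$ to pairs with at least one point in $\Omega'$.

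*Proof for (II) and (III).* Fix $\Omega'\Subset\Omega''\Subset\Omega$ and a Lipschitz constant $L$ for $u$ near $\overline{\Omega''}$. Let $\mathcal P$ be the compact set of pairs of partners with at least one point in $\overline{\Omega'}$. For $0\le\zeta\in C_c^\infty(\Omega'')$ and $\xi$ as above, put
$$\ell(X,Y)=\frac{\zeta(X)+\zeta(Y)}L-(\xi(X)-\xi(Y))\cdot(Y-X),$$
$$v_i=(u_i-t\zeta)^+\circ(\mathrm{Id}+t\xi)^{-1}.$$

Suppose $\ell>0$ on $\mathcal P$. We claim that the supports of the $v_i$ are at mutual distance at least $1$ for small $t>0$. Let $X,Y$ lie in the supports of $(u_i-t\zeta)^+$ and $(u_j-t\zeta)^+$, with $i\ne j$. The ball of radius $t\zeta(X)/L$ about $X$ lies in $S_i$, and similarly for $Y$. So
$$|X-Y|\ge1+t(\zeta(X)+\zeta(Y))/L .$$
For pairs near $\mathcal P$, the inequality $\ell>0$ keeps the displaced points at distance at least $1$. The other pairs either do not move or are at distance at least $1+c$. This proves the claim.

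Let $Q_i(v)=\int_\Omega|\nabla v|^2-\lambda_iv^2$. Use $|\nabla(u_i-t\zeta)^+|\le|\nabla u_i-t\nabla\zeta|$ and $((u_i-t\zeta)^+)^2\ge u_i^2-2t\zeta u_i$, and change variables. This gives
$$Q_i(v_i)\le Q_i(u_i)+t\Bigl(2\int\zeta\,d\sigma_i-\mathcal S_i(\xi)\Bigr)+o(t),$$
where $\sigma_i,\mathcal S_i$ are the contributions of $u_i$. Minimality therefore implies
$$\ell>0\text{ on }\mathcal P\quad\Longrightarrow\quad \mathcal J:=2\int\zeta\,d\sigma-\mathcal S(\xi)\ge0 .$$
In (III) this uses the Rayleigh quotients of the $v_i$ and our normalization.

Thus the open convex cone $\{(\ell-g,\mathcal J+\tau):g>0,\ \tau>0\}\subset C(\mathcal P)\times\mathbb R$ omits the origin. By Hahn–Banach there are $c\ge0$ and a measure $\Pi\ge0$, not both zero, with $c\mathcal J\ge\frac12\int\ell\,d\Pi$ for all $(\zeta,\xi)$. Taking $\xi=0$ and $\zeta=1$ on $\overline{\Omega'}$ shows that $c>0$. Normalize $c=1$ and symmetrize $\Pi$. Now $\xi=0$ gives $\mathfrak m\le2L\sigma$, and $\zeta=0$ with $\pm\xi$ gives (2.3). ∎

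From now on $\Omega'$ contains the points under consideration. In a graph chart, let $\omega(x,r)$ be the diameter of the set of vectors $Y'-X'$, where $X'=(x',f(x'))$, $|x'-x|<r$, and $Y'$ is a partner of $X'$.

**Lemma 2.3.** *Let $X_*=(x_*,f(x_*))$ have a unique partner $X_*+\nu_*$. Suppose $X_k=(x_k,f(x_k))\to X_*$, $r_k\to0$, and*
$$\omega(x_k,r)\le\Lambda r^\gamma\qquad(r\ge r_k)$$
*for some $\Lambda,\gamma>0$. There is $\alpha>0$, depending only on $u$ and $X_*$, such that*
$$r_k^{-1}u(X_k+r_kZ)\to\alpha(-Z\cdot\nu_*)^+$$
*locally uniformly. Moreover, $r_k^{-m}\sigma(X_k+r_k\cdot)$ and $r_k^{-m}\mathfrak m(X_k+r_k\cdot)$ converge weakly to $\alpha\mathcal H^m$ and $\alpha^s\mathcal H^m$ on $\nu_*^\perp$.*

*Proof.* We may take $\gamma<1$. Choose partners $X_k+\nu_k$, so that $\nu_k\to\nu_*$. At almost every point of the graph the normal points to the partner. Hence
$$|(X-X_k)\cdot\nu_k|\le Cr^{1+\gamma}\quad\text{on }\partial S_i\cap B_r(X_k),\qquad r_k\le r\le r_0.\tag{2.5}$$

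Put $\alpha_k(r)=-\frac2{|B_r|}\int_{B_r(X_k)}\nabla u\cdot\nu_k$. Integration by parts, justified by mollification, gives for almost every $r$
$$\alpha_k'(r)=-\frac2{r|B_r|}\int_{B_r(X_k)}(X-X_k)\cdot\nu_k\;d(\Delta u).$$
By (2.1) and (2.5), $|\alpha_k'(r)|\le Cr^{\gamma-1}$ on $[r_k,r_0]$.

The hypothesis also gives $\omega(x_*,r)\le\Lambda(2r)^\gamma$ for all $r>0$. So the analogous function $\alpha_*(r)$ at $X_*$ has a limit $\alpha$ as $r\to0$. Since $\alpha_k(r)\to\alpha_*(r)$ for fixed $r$, we obtain $\alpha_k(r_k)\to\alpha$.

The rescaled functions are uniformly Lipschitz. By (2.5), any limit is harmonic in $\{Z\cdot\nu_*<0\}$ and zero elsewhere. By reflection and Liouville's theorem it is a multiple of $(-Z\cdot\nu_*)^+$, and the multiple is $\lim\alpha_k(r_k)=\alpha$.

This also applies to the constant sequence $X_*$. At $X_*$ the set $S_i$ contains a tangent $C^{1,\gamma}$ domain, in which $u$ is positive and superharmonic. Hopf's lemma for such domains gives $\alpha>0$.

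Taking Laplacians gives the convergence of $\sigma$. The rescaled gradients converge boundedly and almost everywhere. When $s=2$, insert $\xi=\zeta((X-X_k)/r_k)\nu_*$ in (2.3) and use $Y-X\to\nu_*$. This gives the convergence of $\mathfrak m$. ∎

## 3. Good points of semiconvex functions

Let $F$ be defined on an open subset of $\mathbb R^m$. Call $x_0$ a *good point* of $F$ if $F$ is differentiable at $x_0$ and there is $\eta>0$ such that, for all small $h$, the set
$$\bigl\{x:\ |x-x_0|^2+|F(x)-F(x_0)-DF(x_0)(x-x_0)|\le h\bigr\}$$
contains $B_{h^{2/3-\eta}}(x_0)$ and has measure at least $h^{m/2+1/6-\eta}$.

**Proposition 3.1.** *If $F$ is semiconvex, the points that are not good form a set of dimension at most $m-\frac12$.*

*Proof.* Work in a small ball, and choose $v=F+\Lambda|x|^2$ with $v-|x|^2$ convex there. Extend $v$ to a Lipschitz convex function on $\mathbb R^m$. Its Legendre transform $v^*$ has a bounded domain with nonempty interior. Put
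$$g_x(p)=v(x)+v^*(p)-x\cdot p\ge0,\qquad P_h(x)=\{p:g_x(p)\le h\}.$$

*An integral bound.* We first show that
$$\int_{\mathbb R^m}|P_h(x)|^2dx\le Ch^m.\tag{3.1}$$
The function $v_h(x)=h\log\int e^{(x\cdot p-v^*(p))/h}dp$ is smooth and strictly convex. Its gradient is bounded independently of $h$, so $\int\det D^2v_h\le C$.

The matrix $hD^2v_h(x)$ is the covariance of the probability density proportional to $e^{-g_x/h}$. That density is at most $e/|P_h(x)|$. By Chebyshev's inequality, half its mass lies in an ellipsoid of volume $C\det(hD^2v_h(x))^{1/2}$. Thus $|P_h(x)|^2\le Ch^m\det D^2v_h(x)$, and (3.1) follows.

*First exceptional set.* Fix a small $\eta>0$ and define $\beta$ by $1/(1+\beta)=\frac23-\eta$. Outside a set of dimension at most $m-1+\beta$, the measure $\Delta v$ satisfies $\Delta v(B_r(x_0))=O(r^{m-1+\beta})$. Fix such an $x_0$, take $p_0\in\partial v(x_0)$, and let
$$R(z)=v(x_0+z)-v(x_0)-p_0\cdot z\ge0.$$
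The mean of $R$ on $\partial B_r$ is $c\int_0^rt^{1-m}\Delta v(B_t(x_0))\,dt=O(r^{1+\beta})$. By subharmonicity,
$$R(z)\le C|z|^{1+\beta}.\tag{3.2}$$

For $p\in P_h(x_0)$ we have $(p-p_0)\cdot z\le h+R(z)$ for all $z$. Hence $|p-p_0|\le Ch^{1/3+\eta}$. Since $g_{x_0+z}(p)=g_{x_0}(p)+R(z)-(p-p_0)\cdot z$, it follows for small $h$ that
$$P_h(x_0)\subset P_{2h}(x)\qquad\text{whenever }|x-x_0|\le h^{2/3}.\tag{3.3}$$

*Second exceptional set.* Let $r=h^{2/3}$. By (3.1), the set where $|P_{2h}|>h^{m/2-1/6+\eta}$ has measure at most $Ch^{1/3-2\eta}=Cr^{1/2-3\eta}$. Let $N_h$ be the set of centres of $r$-balls contained in it. Then $N_h$ is covered by $Cr^{-m+1/2-3\eta}$ balls of radius $2r$. So the points lying in $N_h$ for infinitely many dyadic $h$ form a set of dimension at most $m-\frac12+3\eta$.

*Conclusion.* If $x_0$ avoids both exceptional sets, (3.3) gives $|P_h(x_0)|\le Ch^{m/2-1/6+\eta}$ for all small $h$.

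Let $z$ satisfy $z\cdot(p-p_0)\le h$ on $P_h(x_0)$. Since $g_{x_0}$ is convex and vanishes at $p_0$, we get $z\cdot(p-p_0)\le\max(h,g_{x_0}(p))$ for all $p$. Therefore
$$R(z)=\sup_p\,[z\cdot(p-p_0)-g_{x_0}(p)]\le h.$$
So $\{R\le h\}$ contains $h$ times the polar body of $P_h(x_0)-p_0$. By John's lemma,
$$|\{R\le h\}|\ge ch^m/|P_h(x_0)|\ge ch^{m/2+1/6-\eta}.$$
Together with (3.2) and $R(z)\ge|z|^2$ near $0$, this shows that $x_0$ is good. Finally let $\eta\to0$, so that $\beta\to\frac12$. ∎

## 4. Regularity at good points

### 4.1 Setting

Let $U,V\subset\mathbb R^m$ be open balls. Let $b$ be smooth near $\overline U\times\overline V$, with $\det D^2_{xy}b\ne0$. Let $F\in C(U)$ and $G\in C(V)$ satisfy
$$F(x)+G(y)\ge b(x,y).$$
Let $\Gamma$ be a set of pairs, again called partners, on which equality holds. Write $\Gamma(E)$ and $\Gamma^{-1}(E)$ for the sets of partners of points of $E$. Let $\pi$ be a measure concentrated on $\Gamma$ whose marginals $\mu,\mu^*$ have bounded densities.

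A pair $z_0=(x_0,y_0)\in\Gamma$ is *source-admissible* if:

**(A1)** Every $x$ near $x_0$ has a partner, and all its partners tend to $y_0$ as $x\to x_0$.

**(A2)** There is $a>0$ such that $r_k^{-m}\mu(x_k+r_k\cdot)\rightharpoonup a\,dx$ whenever $x_k\to x_0$, $r_k\to0$, and, for some $\Lambda,\gamma>0$ independent of $k$,
$$\operatorname{diam}\Gamma(B_r(x_k))\le\Lambda r^\gamma\qquad(r\ge r_k).$$

*Target-admissible* is defined by exchanging $x$ and $y$.

At $z=(\bar x,\bar y)\in\Gamma$ near $z_0$, put $B=D^2_{xy}b(z)$ and use the standard *normal coordinates*
$$p=B^{-T}\bigl(D_yb(x,\bar y)-D_yb(z)\bigr),\qquad q=D_xb(\bar x,y)-D_xb(z).$$
They are defined on neighbourhoods of fixed size. The functions
$$\varphi(p)=F(x)+G(\bar y)-b(x,\bar y),\qquad\psi(q)=F(\bar x)+G(y)-b(\bar x,y)$$
are nonnegative and vanish at $0$. Write
$$b(x,y)-b(x,\bar y)-b(\bar x,y)+b(z)=p\cdot q+E(p,q).$$
By construction $E$ and $D_pE$ vanish at $p=0$, while $E$ and $D_qE$ vanish at $q=0$. Thus
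$$\varphi(p)+\psi(q)\ge p\cdot q+E(p,q),\qquad|E(p,q)|\le C|p|^2|q|^2,\tag{4.1}$$
and the first inequality is an equality on $\Gamma$.

**Lemma 4.1.** *Let $z_0$ be source-admissible, let $\Gamma\ni z_k=(x_k,y_k)\to z_0$, and let $h_k\to0$. Suppose $\operatorname{diam}\Gamma(B_r(x_k))\le\Lambda r^{1/2}$ for $r\ge h_k^{1/3}$. Let $|p_k|\le h_k^{1/3}$, and let $M_k$ have singular values in $[ch_k^{2/3},Ch_k^{1/3}]$. Then, in normal coordinates at $z_k$,*
$$|\det M_k|^{-1}\mu(p_k+M_k\,\cdot)\rightharpoonup a\,dp .$$

*Proof.* If $|x_k'-x_k|\le Ch_k^{1/3}$, then $\operatorname{diam}\Gamma(B_r(x_k'))\le Cr^{1/6}$ for all $r\ge h_k$. By (A2), the cube of side $h_k$ centred at $x_k'$ has mass $(a+o(1))h_k^m$. This is uniform in $x'_k$, since that sequence is arbitrary. Tile by such cubes. After rescaling, their diameters tend to zero. The Jacobian of $x\mapsto p$ on them tends to $1$, and the claim follows. ∎

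The same holds on the target side, with another positive constant.

### 4.2 Strict convexity

**Proposition 4.2.** *Let $z_0$ be source-admissible and let $x_0$ be a good point of $F$. There is $\eta\in(0,\frac1{12})$ such that, near the origin in normal coordinates at $z_0$:*

*(a) $|p|\le C\varphi(p)^{1/3+\eta}$ and $|q|\le C\psi(q)^{1/3+\eta}$;*

*(b) on $\Gamma$, $|q|\le C|p|^{1/2+\eta}$ and $|p|\le C|q|^{1/2+\eta}$;*

*(c) there are no $e\ne0$ and $C$ such that $e\cdot q\le C(|q|^2+\psi(q))$ for all $(p,q)\in\Gamma$ near the origin.*

*Proof.* Since $x_0$ is good, for some small $\eta$ and all small $h$,
$$B_{h^{2/3-\eta}}\subset\{\varphi\le h\},\qquad|\{\varphi\le h\}\cap B_{\sqrt h}|\ge h^{m/2+1/6-\eta}.\tag{4.2}$$

*Step 1: the bounds on $q$.* Suppose $q\neq0$ and $\psi(q)\le h$. Use (4.1) with $p=h^{2/3-\eta}q/|q|$. Since $|p|^2=o(h)$, this gives $|q|\le3h^{1/3+\eta}$, the second half of (a). On $\Gamma$ we have $\varphi+\psi\le2|p||q|$, so the first half of (b) follows.

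*Step 2: convex approximation.* Define the finite convex function
$$w_h(p)=\sup\{p\cdot q-\psi(q):\ (p',q)\in\Gamma,\ |p'|\le h^{1/3}\}.$$
It satisfies $w_h\ge0=w_h(0)$. The slopes involved obey $|q|^2=o(h^{1/3})$. By (4.1),
$$w_h(p)\le\varphi(p)+o(h^{1/3})|p|^2\ \text{ near }0,\qquad |w_h-\varphi|=o(h)\ \text{ on }\overline B_{h^{1/3}},\tag{4.3}$$
where the neighbourhood in the first inequality does not depend on $h$. Also, for $(p,q)\in\Gamma$ with $|p|\le h^{1/3}$,
$$w_h(p')\ge w_h(p)+q\cdot(p'-p)-o(h)\qquad\text{for all }p'\in\mathbb R^m.\tag{4.4}$$

*Step 3: volume of sections.* The convex set $Z_h=\{w_h\le2h\}\cap\overline B_{h^{1/3}}$ contains $B_{h^{2/3-\eta}}$ and $\{\varphi\le h\}\cap B_{\sqrt h}$. By John's lemma there are $p_h$ and a positive symmetric matrix $M_h$ with
$$p_h+M_hB_1\subset Z_h\subset p_h+mM_h\overline B_1.$$
The eigenvalues of $M_h$ lie in $[ch^{2/3-\eta},h^{1/3}]$. By (4.4), all partners of points of $p_h+M_hB_{1/2}$ satisfy $|M_hq|\le6h$. Lemma 4.1 and the upper bound on $\mu^*$ give
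$$c\det M_h\le\mu(p_h+M_hB_{1/2})\le\mu^*(6hM_h^{-1}\overline B_1)\le\frac{Ch^m}{\det M_h}.$$
Hence $|Z_h|\le Ch^{m/2}$.

Let $p\in Z_h$ with $|p|\ge2\sqrt h$. By (4.2), some slice of $Z_h\cap B_{\sqrt h}$ perpendicular to $p$ has $(m-1)$-measure at least $h^{m/2+1/6-\eta}/(2\sqrt h)$. The cone over this slice with vertex $p$ lies in $Z_h$. Therefore $|p|\,h^{m/2-1/3-\eta}\le Ch^{m/2}$, and
$$Z_h\subset B_{Ch^{1/3+\eta}}.\tag{4.5}$$

For small $p\ne0$, take $h=\max(\varphi(p),|p|^3)$. Then $p\in Z_h$, and (4.5) excludes $h=|p|^3$. This completes (a), and the rest of (b) follows as in Step 1.

*Step 4: proof of (c).* Suppose such an $e$ exists. Take $p=te$ with $t>0$ small, and a partner $q$. By (a), $H=\varphi(p)+\psi(q)$ is positive, and
$$H=p\cdot q+E(p,q)\le C|p|\bigl(|q|^2+\psi(q)\bigr)+CH^{4/3}\le CH^{1+3\eta}.$$
This is impossible, because $H\to0$ as $t\to0$. ∎

### 4.3 Regularity

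We use two known results.

**Interior Monge–Ampère regularity** (Pogorelov, Calabi, Cheng–Yau; see [F]). Let $W$ be a convex Alexandrov solution of $\det D^2W=c_0>0$ in a bounded convex domain, with constant boundary values. Then $W$ is smooth inside and $D^2W>0$. Interior bounds for its derivatives and for $(D^2W)^{-1}$ depend only on $m$, two-sided bounds for $c_0$, the inner and outer radii of the domain, and the distance to the boundary.

**Small perturbation theorem** [DF, Theorems 4.3 and 5.3]. Let $\mathcal C_1,\mathcal C_2$ be closed sets with $B_{1/3}\subset\mathcal C_l\subset B_3$. Let a $c$-convex potential $v$, with $\partial_cv(\mathcal C_1)\subset B_3$, transport a density on $\mathcal C_1$ to a density on $\mathcal C_2$. Suppose both densities are Hölder continuous and sufficiently close to $1$ uniformly. Suppose the smooth cost $c$ is sufficiently close to $-p\cdot q$ in $C^3(B_3\times B_3)$, and $v$ is sufficiently close to $|p|^2/2$ uniformly on $B_3$. Then $v\in C^{2,\gamma}$ near $0$ for some $\gamma>0$.

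**Proposition 4.3.** *Let $z_0$ be both source- and target-admissible, and let $x_0$ be a good point of $F$. Near $z_0$, the set $\Gamma$ is the graph of a homeomorphism $T$ between neighbourhoods of $x_0$ and $y_0$, with $T,T^{-1}\in C^{1/2}$ and $F,G\in C^{1,1/2}$.*

*If also $\mu,\mu^*$ have positive Hölder densities near these points, then $F,G\in C^{2,\gamma}$ and $T$ is a $C^{1,\gamma}$ diffeomorphism there, for some $\gamma>0$.*

*Proof.* Let $\eta$ be as in Proposition 4.2, and put $\kappa=\frac13+\frac\eta2$. Take $z\in\Gamma$, $h>0$ and an invertible matrix $M$. Call $(z,h,M)$ *$\epsilon$-quadratic* if $\|M\|\le h^\kappa$, $\|hM^{-T}\|\le h^\kappa$, and, in normal coordinates at $z$,
$$\Bigl|\frac{\varphi(Mp)}h-\frac{|p|^2}2\Bigr|\le\epsilon,\qquad\Bigl|\frac{\psi(hM^{-T}q)}h-\frac{|q|^2}2\Bigr|\le\epsilon\qquad(|p|,|q|\le4).$$
Along a sequence of triples, $\varphi_k,\psi_k,\Gamma_k$ denote the objects rescaled in this way. We write $\pi_k$ for the rescaled measure $\pi/|\det M|$.

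We will use the following observation twice. Let a measure $\pi_\infty$ be carried by the graph of $\partial W$, with $W$ convex, and let its second marginal be absolutely continuous. Almost every $q$ lies in $\partial W(p)$ for at most one $p$. Hence
$$\pi_\infty(D\times\mathbb R^m)=\pi_\infty(\mathbb R^m\times\partial W(D))\quad\text{for compact }D.\tag{4.6}$$

**Step 1. For every $\epsilon>0$ there are $\epsilon$-quadratic triples $(z_0,h,M)$ with $h$ arbitrarily small.**

Take $h=h_k\to0$ and $M=M_h$ from the preceding proof. By (4.2) and (4.5), both $\|M\|$ and $\|hM^{-1}\|$ are $O(h^{1/3+\eta})$.

Let $W_k(p)=w_h(Mp)/h$. By (4.5) and convexity, $\{W_k\le2\}=M^{-1}Z_h$. This set contains a unit ball and lies in $\overline B_{2m}$, so $W_k(p)\ge|p|/m-2$.

Along a subsequence, $W_k$ epi-converges to a lower semicontinuous convex function $W:\mathbb R^m\to[0,\infty]$ with $W(0)=0$, and $W_k^*$ epi-converges to $W^*$. The interiors $O,O^*$ of the domains of $W,W^*$ are nonempty, and on them the convergence is locally uniform [RW, Theorems 7.6, 7.17, 11.34].

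By (4.3), $\varphi_k-W_k\to0$ locally uniformly. By (4.4), limits of points of $\Gamma_k$ lie in the graph of $\partial W$. Also by (4.4), the $\Gamma_k$-partners of a compact subset of $O$ stay bounded.

The partners of a compact subset of $O^*$ also stay bounded. To see this, consider a corresponding unscaled pair $(p,q)$. It lies near the origin by target-admissibility, and $|q|=O(h^{1/3+\eta})$. Proposition 4.2(a) gives $h^{1/3}|p|^2\le C(\varphi(p)+h)$. So (4.3) and (4.1) give
$$w_h(p)\le(1+o(1))\varphi(p)+o(h),\qquad(1-o(1))\varphi(p)\le p\cdot q+o(h).$$
In rescaled variables, $W_k(p)\le(1+o(1))\,p\cdot q+o(1)$. But $W_k^*$ is bounded on a ball of fixed radius $\delta$ about $q$, so $W_k(p)\ge p\cdot q+\delta|p|-C$. Hence $p$ is bounded.

By Lemma 4.1, the first marginal of $\pi_k$ tends to $a\,dp$. The second is $t_k=h^m/(\det M)^2$ times a measure tending to a positive multiple of $dq$. The two boundedness statements show that $c\le t_k\le C$.

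Pass to a limit $\pi_\infty$, carried by the graph of $\partial W$. Its marginals are at most $a\,dp$ and $a'dq$ for some $a'>0$, with equality on $O$ and $O^*$. Boundaries of convex sets are null, so (4.6) gives
$$a'|\partial W(D)|=a|D\cap O|\qquad\text{for every compact }D\subset\mathbb R^m.\tag{4.7}$$

We claim that the compact set $\{W=0\}$ lies in $O$. Otherwise it contains a boundary point $\bar p$ of the compact convex set $Z=\{W\le1\}$. The convex set
$$Q=\{q:\ q\cdot(p-\bar p)<1\text{ for all }p\in Z\}$$
then contains a ball and a ray, so $|Q|=\infty$. For $q\in Q$, convexity gives $W(p)>q\cdot(p-\bar p)$ outside $Z$. So $W(p)-q\cdot p$ attains its minimum in $Z$. Thus $Q\subset\partial W(Z)$, contradicting (4.7).

It follows that $\{W<\delta\}\Subset O$ for small $\delta$. By (4.7) and interior regularity, $W$ is smooth near $0$ with $D^2W(0)>0$. So $W^*$ is smooth near $0$ too. Equality in (4.1) and the boundedness of partners give $\psi_k\to W^*$ uniformly near $0$.

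Put $L=D^2W(0)^{-1/2}$. By Taylor's formula, $(z_0,\theta^2h,\theta ML)$ is $\epsilon$-quadratic if $\theta$ is small and then $k$ is large.

**Step 2. Passing to a smaller scale.**

Let $\epsilon_0=10^{-4}$. We claim that there is $\theta=\theta(m)\in(0,1)$ with the following property. Fix $\Lambda$. Suppose $(z,h,M)$ is $\epsilon_0$-quadratic, $z=(\bar x,\bar y)$, and
$$\operatorname{diam}\Gamma(B_r(\bar x)),\ \operatorname{diam}\Gamma^{-1}(B_r(\bar y))\le\Lambda r^{1/2}\qquad(r\ge h^{1/3}).\tag{4.8}$$
If $h+|z-z_0|$ is small enough, depending on $\Lambda$, then $(z,\theta^2h,M')$ is $\epsilon_0$-quadratic for some $M'$.

It suffices to prove this along a subsequence of any sequence of such triples with $h\to0$ and $z\to z_0$. By (4.8), unscaled partners $q$ of points of $M\overline B_4$ satisfy $|q|\le Ch^{1/6}$. For $p'\in M\overline B_4$ we therefore have $|E(p',q)|\le Ch^{2\kappa+1/3}=o(h)$. After rescaling,
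$$\varphi_k(p')\ge\varphi_k(p)+q\cdot(p'-p)-o(1)\qquad\bigl((p,q)\in\Gamma_k,\ |p|,|p'|\le4\bigr).\tag{4.9}$$

Suppose the triples are $\epsilon$-quadratic with $\epsilon\le\epsilon_0$. Take $p'-p$ of length $2\sqrt\epsilon$ in the direction of $q-p$, and argue symmetrically for $\psi_k$. For large $k$ this gives
$$|p-q|\le3\sqrt\epsilon\qquad\text{if }(p,q)\in\Gamma_k\text{ and }\min(|p|,|q|)\le3.\tag{4.10}$$

By (4.9) and (4.10), $\varphi_k$ is within $o(1)$ of a convex $4$-Lipschitz function on $\overline B_3$. Along a subsequence it converges uniformly there to a convex function $W$, which we extend by $+\infty$. Limits of pairs in $\Gamma_k$ with $|p|\le3$ lie in the graph of $\partial W$. Equality in (4.1) then gives $\psi_k\to W^*$ uniformly on $B_2$.

The computation giving (4.10) also shows that subgradients of $W$ at $p\in B_2$ lie within $3\sqrt{\epsilon_0}$ of $p$. As in Step 1, Lemma 4.1 and (4.6) now show that $\det D^2W$ is constant in $B_{3/2}$. The constant lies in $[2^{-m},2^m]$, because $B_{1/2}\subset\partial W(B_1)\subset B_2$.

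The section $\{W<\frac12\}$ lies between $B_{1/2}$ and $B_{3/2}$, and $W\ge W(0)=0$. Interior regularity gives dimensional $C^3$ bounds for $W$ and $W^*$ near $0$. It also bounds $L=D^2W(0)^{-1/2}$ and $L^{-1}$.

Take $M'=\theta ML$. The new quadratic errors are at most $C\theta+o(1)$. The new norm bounds hold if $C\theta\le\theta^{2\kappa}$. Since $2\kappa<\frac34$, a small dimensional $\theta$ meets both requirements.

**Step 3. Iteration at all nearby pairs.**

By Proposition 4.2(b) and (A1), the bounds in (4.8) hold at $z_0$ for all $r>0$, with some constant $\Lambda_0$. Put $\Lambda=\max(2\Lambda_0,\theta^{-2/3})$.

Choose an $\epsilon_0/2$-quadratic triple $(z_0,h_0,M_0)$ with $h_0$ very small. For $z\in\Gamma$ close enough to $z_0$, the triple $(z,h_0,M_0)$ is $\epsilon_0$-quadratic by continuity. By inclusion of balls, the bounds in (4.8) hold at $z$ for $r\ge h_0^{2/3}$.

Let $h_j=\theta^{2j}h_0$. Suppose there is an $\epsilon_0$-quadratic triple $(z,h_j,M_j)$ and that the bounds in (4.8) hold for $r\ge h_j^{2/3}$. The norm bounds and (4.10) give
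$$\operatorname{diam}\Gamma\bigl(B_{h_j^{2/3}}(\bar x)\bigr)\le Ch_j^\kappa\le h_j^{1/3},$$
and likewise for $\Gamma^{-1}$. By the choice of $\Lambda$, the bounds in (4.8) extend to $r\ge h_{j+1}^{2/3}$. Step 2 supplies the next triple.

By induction these bounds hold for all $r>0$, at every $z\in\Gamma$ near $z_0$. So $\Gamma$ is locally the graph of a homeomorphism $T$ with $T,T^{-1}\in C^{1/2}$. The inequality $F+G\ge b$, with equality on this graph, gives
$$DF(x)=D_xb(x,T(x)),\qquad DG(y)=D_yb(T^{-1}(y),y).\tag{4.11}$$
Hence $F,G\in C^{1,1/2}$.

**Step 4. Hölder densities.**

Take an $\epsilon$-quadratic triple at $z_0$, with $\epsilon$ small and then $h$ small. In rescaled variables set $\mathcal C_1=\overline B_1$ and $\mathcal C_2=T(\mathcal C_1)$. By (4.10), $\mathcal C_2$ lies between the balls of radii $1\pm3\sqrt\epsilon$.

By continuity and equality of masses, the two densities are $1+O(\sqrt\epsilon)+o(1)$ after division by a common constant. The rescaled error $h^{-1}E(Mp,hM^{-T}q)$ tends to zero in $C^3$, because $E$ vanishes to fourth order and $4\kappa>1$.

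The small perturbation theorem gives $F\in C^{2,\gamma}$. By (4.11), $T\in C^{1,\gamma}$. Its Jacobian is a ratio of positive densities, so $T^{-1}\in C^{1,\gamma}$ and $G\in C^{2,\gamma}$. ∎

If $\rho,\rho^*$ denote the densities, differentiating (4.11) gives
$$\det\bigl(D^2F-D^2_{xx}b(x,T)\bigr)=|\det D^2_{xy}b(x,T)|\,\frac{\rho(x)}{\rho^*(T(x))}.$$
The matrix on the left is positive definite, and $G$ satisfies a symmetric equation. Schauder theory gives, for $l\ge2$,
$$F,G\in C^{l,\gamma}\ \text{ and }\ \rho,\rho^*\in C^{l-1,\gamma}\quad\Longrightarrow\quad F,G\in C^{l+1,\gamma}.\tag{4.12}$$

## 5. Proof of Theorem 1

Countably many charts from Lemma 2.1(a) cover the graph points. In each chart $F=-f$ is semiconvex. By Proposition 3.1, it suffices to prove that $X_0=(x_0,f(x_0))\in\mathcal F_i$ is regular whenever $x_0$ is a good point of $F$.

*Reduction to Section 4.* Let $b(x,y)=\sqrt{1-|x-y|^2}$. Its mixed Hessian is positive definite for $|x-y|<1$. By (2.2), any partner of $X_0$ satisfies $D_xb(x_0,y)=DF(x_0)$. So $X_0$ has a unique partner $Y_0$, and $Y_0\in\partial S_j\cap\Omega$ for some $j\neq i$.

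Choose small balls $V\ni y_0$ and then $U\ni x_0$, so that all partners of the graph over $U$ are close to $Y_0$ and project into $V$. Set
$$G(y)=\sup_{x\in U}\,[b(x,y)-F(x)].$$
By (2.2), these partners lie on the Lipschitz graph of $G$. Let $\Gamma$ and $\pi$ be the projections to $U\times V$ of these pairs and of $\Pi$ restricted to them.

The marginals have bounded densities by (2.1) and Lemma 2.2. Property (A1) follows from uniqueness of the partner. Since $Y-X=(y-x,b(x,y))$ for partners, Lemma 2.3 gives (A2). Thus Proposition 4.2 applies.

*$Y_0$ is not a cusp point.* Proposition 4.2(b), property (A2) and the symmetry of $\Pi$ give
$$\mathfrak m(B_{Cr^{1/2}}(Y_0))\ge\mu(B_r(x_0))\ge cr^m.$$
Since $\mathfrak m\le C\sigma$, this is incompatible with Lemma 2.1(b).

*$Y_0$ has no other partner.* Suppose $X_1\ne X_0$ is one. As $Y_0$ is not a cusp point, $X_1-Y_0$ is not parallel to $\nu_0=Y_0-X_0$. Every $Y\in A_j$ satisfies
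$$(Y-Y_0)\cdot(X_1-Y_0)\le\tfrac12|Y-Y_0|^2.\tag{5.1}$$
The partners of points near $X_0$ have the form
$$Y=\bigl(y,\,f(x_0)+b(x_0,y)\bigr)+\psi(q)e_n .$$
The first term parametrizes the unit sphere about $X_0$. Hence $Y-Y_0=Pq+O(|q|^2+\psi(q))$, where $P$ is a linear isomorphism onto $\nu_0^\perp$. Then (5.1) contradicts Proposition 4.2(c), with $e=P^T(X_1-Y_0)\ne0$.

*Smoothness.* Lemma 2.1(a) now applies at $Y_0$ with direction $-e_n$. All partners of nearby points of $\partial S_j$ lie on the graph over $U$. So $\partial S_j$ is locally the graph of $G$, and $\mu^*$ is locally the projection of $\mathfrak m$. Lemma 2.3 shows that $(x_0,y_0)$ is target-admissible.

By Proposition 4.3, both boundaries are $C^{1,1/2}$. Boundary Schauder estimates and Hopf's lemma show that $|\nabla u|$ is positive and Hölder continuous on them. Lemma 2.3 identifies $\mathfrak m=|\nabla u|^s\mathcal H^m$ there. The second part of Proposition 4.3 then gives $F,G\in C^{2,\gamma}$.

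If the boundaries are $C^{l,\gamma}$, then $u$ is $C^{l,\gamma}$ up to them and the densities are $C^{l-1,\gamma}$. By (4.12) and induction, the boundaries and $u$ are smooth. Hence $X_0$ is regular.

At any regular point, the partner map preserves the measure $|\nabla u|^s\mathcal H^m$. Its differential $I+D\nu$ is invertible, and is nonnegative by the exterior ball condition. This gives $\kappa_l<1$ and (1.1). ∎

## 6. Proof of Theorem 2

Let $n=2$.

**Step 1. Mass of arcs.** Near a graph point, there is $N$ such that all small boundary arcs $I$ satisfy
$$c|I|^N\le\mathfrak m(I)\le C|I|.\tag{6.1}$$

The upper bound follows from (2.1). For the lower bound, take a Lipschitz subdomain of $S_i$ that agrees with $S_i$ near the point. Let $\mathcal G$ be its Green function, extended by zero. By the maximum principle, $u\ge2c\,\mathcal G$ away from the pole.

Near the point, $u-c\,\mathcal G$ is thus positive in $S_i$ and zero elsewhere, so its Laplacian is nonnegative on $\partial S_i$. This means that $\sigma$ dominates a multiple of harmonic measure. Harmonic measure is doubling in Lipschitz domains [JK], which gives (6.1) for $\sigma$.

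At almost every point the semiconcave function $f$ is twice differentiable, and Lemma 2.3 applies there with $X_k=X_*$. So $d\sigma=\alpha\,d\mathcal H^1$ and $d\mathfrak m=\alpha^sd\mathcal H^1$. When $s=2$, the Cauchy–Schwarz inequality finishes the proof of (6.1).

**Step 2. Matched arcs are regular.** Suppose each point of two open arcs of graph points has exactly one partner, and the partner map is a homeomorphism $T$ between the arcs.

Then $T$ preserves $\mathfrak m$, so $T$ and $T^{-1}$ are locally Hölder by (6.1). By (4.11) the arcs are locally $C^{1,\gamma}$. As in Section 5, the densities are then positive and Hölder. The one-dimensional equation $|T'|=\rho/(\rho^*\circ T)$, together with (4.11) and boundary Schauder estimates, gives smoothness by induction.

**Step 3. Branches.** Let $X_0\in\partial S_i\cap\Omega$. Take a partner $Y$ and a unit vector $\tau\perp Y-X_0$. A *branch of type $(Y,\tau)$* is a Lipschitz arc of graph points
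$$\{X_0+x\tau+f(x)(Y-X_0):0<x<\delta\},\qquad f(0^+)=0,$$
all of whose partners tend to $Y$ as $x\to0$. We claim that near $X_0$ the set $\partial S_i\setminus\{X_0\}$ consists of two or four branches of distinct types.

At a graph point this holds because the derivative of a semiconcave function has one-sided limits.

At a cusp point take $X_0=0$. The partners lie in a closed half-circle, since $0\in\overline{S_i}$, but in no open half-circle. So we may assume that $\pm e_2$ are partners. Near $0$, the set $S_i$ then lies in the two horns $\{|X_2|<X_1^2\}$.

Suppose $S_i$ accumulates at $0$ in the right horn. Then every partner of $0$ satisfies $Y_1\le0$. If $X\to0$ in that horn and $Y\in C_i$ satisfies $|X-Y|\le1$, then $X\cdot Y>0$, because $|Y|\geq1$. So such $Y$ can accumulate only at $\pm e_2$.

Consequently, in that horn, $\{d_i>1\}=\{f_-<X_2<f_+\}$. Here $f_\pm$ are defined as in (2.2) from the parts of $C_i$ near $\pm e_2$. If $f_+\le f_-$ along a sequence $x\downarrow0$, then $S_i$ has arbitrarily small components compactly contained in $\Omega$. This is impossible, since $-\Delta u_i=\lambda_iu_i$ in them and $u_i=0$ on their boundaries.

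So $f_-<f_+$ on some interval $(0,\delta)$. The region between the graphs is connected and lies in $S_i$. Its two sides are branches of types $(\pm e_2,e_1)$. The left horn is treated in the same way, and the claim follows.

**Step 4. Matching branches.** Let $\mathcal B$ be a branch at $X_0$ of type $(Y_0,\tau)$, with $Y_0\in\Omega$. Choose coordinates with $X_0=0$, $\tau=e_1$ and $Y_0=e_2$.

Take two pairs of partners near $(X_0,Y_0)$, with abscissas $(x,y)$ and $(x',y')$. The distance constraint gives $b(x,y)+b(x',y')\ge b(x,y')+b(x',y)$. Since $b_{xy}>0$,
$$(x-x')(y-y')\ge0.\tag{6.2}$$

In particular, partners of points of $\mathcal B$ near $X_0$ have $y\ge0$. They cannot all equal $Y_0$ along an arc, because arcs have positive mass and $\mathfrak m$ has no atoms. So by Step 3 there is a branch $\mathcal B^*$ at $Y_0$ of type $(X_0,e_1)$. Near the endpoints, all partners of $\mathcal B$ lie in $\mathcal B^*\cup\{Y_0\}$, and all partners of $\mathcal B^*$ lie in $\mathcal B\cup\{X_0\}$.

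Suppose a point of one of these arcs, endpoint included, had two partners on the other. By (6.2) it would be the only partner of every point between them, and so an atom of $\mathfrak m$. Hence the partner relation is an increasing homeomorphism between initial parts of the two branches.

By Step 2 these parts are regular. Their normals converge at the endpoints, so they are $C^1$ up to $X_0$ and $Y_0$.

Finally, suppose $X_0$ and $Y_0$ are each other's only partners. The two matchings then combine into a homeomorphism of full neighbourhoods, and Step 2 shows that $X_0$ is regular. The converse is part of the definition. ∎

## 7. Proof of Theorem 3

We need one observation. Suppose $f_i$ is Lipschitz, and a compact set $N$ is at distance more than $1$ from $\operatorname{supp}f_j$ for all $j\ne i$. By (2.4),
$$\int_{N\cap\Omega}\Delta u_i^\varepsilon\le\sum_{j\ne i}\Delta u_j^\varepsilon(N+\overline B_1)\le C.$$
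Test the equation with $\zeta^2(u_i^\varepsilon-\tilde f_i)$, where $\tilde f_i$ is a Lipschitz extension of $f_i$ and $\zeta$ is supported in $N$. This gives a uniform local energy bound. Therefore:

$(*)$ In the interior of $N$, the limit $u_i$ is locally $H^1$ up to $\partial\Omega$ and has trace $f_i$.

### (a) Unequal angles

Take the rhombus of side $1$ with vertices $V_1=(\sqrt3/2,0)$, $V_2=(0,1/2)$, $V_3=-V_1$ and $V_4=-V_2$. With indices modulo $4$, define the sectors
$$\Sigma_l^\delta=(1+\delta)V_l+\{Z:\ |Z|\le1,\ Z\cdot(V_{l\pm1}-V_l)\le0\}.$$
Consecutive sectors are at distance $1+\delta$. Let $\Omega=B_{10}\setminus\bigcup_l\Sigma_l^\delta$. Put $f_1=1$ on $\Sigma^\delta_1\cup\Sigma^\delta_3$ and $f_2=1$ on $\Sigma^\delta_2\cup\Sigma^\delta_4$, with zero data elsewhere. For each small $\delta>0$, take any limit configuration.

*Each sector lies in the interior of its set $A_i$.* Let $P$ be a boundary point of the sector. Suppose $u_i$ vanished on a cone with vertex $P$. Since $u_i=1$ on another such cone, its energy near $P$ would be at least $c\int_0^{r_0}dr/r=\infty$, contrary to $(*)$.

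So $P$ has no partner, and there is no free boundary near $P$. Thus $u_i$ is either positive or identically zero in $\Omega$ near $P$, and the second case has just been excluded.

*Location of partners.* Suppose free boundary points tend to $V_l$ as $\delta\to0$, and their partners tend to $Y$. Then $|Y-V_l|=1$ and $\operatorname{dist}(Y,\Sigma_l^0)\ge1$. So $Y$ lies on the short arc of $\partial B_1(V_l)$ from $V_{l-1}$ to $V_{l+1}$. Also $|Y-V_{l+2}|\ge1$. This forces $Y\in\{V_{l-1},V_{l+1}\}$.

*The two points.* Let $X$ minimize the first coordinate on $A_1\cap\overline B_{1/4}(V_1)$. The set $A_1$ contains $(1+\delta)V_1$ and avoids the unit discs about $(1+\delta)V_2$ and $(1+\delta)V_4$. Hence $X\to V_1$ as $\delta\to0$. Since $X$ is not interior to $A_1$, it lies in $\partial S_1\cap\Omega$.

Suppose all partners of $X$ were near $V_2$. Then Lemma 2.1(a) would apply with a nearly vertical vector $e$ having positive first coordinate. We would get $X-te\in S_1$ for small $t>0$, contradicting minimality. The same argument applies to $V_4$. So $X$ has partners near both $V_2$ and $V_4$, and its angle tends to $2\pi/3$.

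Let $Y$ be a partner of $X$ near $V_2$. It is not interior to $A_2$, so $Y\in\partial S_2\cap\Omega$. Its partners are either all near $V_1$, or near both $V_1$ and $V_3$. Its angle is therefore close to $\pi$ or to $\pi/3$. For small $\delta$ the angles at $X$ and $Y$ differ. ∎

### (b) A large cusp set

Let $D$ be the unit ball of $\mathbb R^m$, $m\ge2$. Let $Z\subset D$ be a product of Cantor sets of positive length. Then $D\setminus Z$ is connected and dense in $D$. Choose a smooth $g\ge0$ on $\mathbb R^m$ with zero set $Z$ and small $C^2$ norm. Put
$$\Omega=D\times(-\tfrac12,\tfrac32),\qquad \mathcal L=\{x\in D,\ -g(x)<X_n<0\},\qquad \mathcal R(x,X_n)=(x,1-X_n).$$

On the unit exterior collar of $\Omega$, define
$$f^-=\bigl(\operatorname{dist}(\cdot,\{X_n\ge-g(x)\})-1\bigr)^+.$$
Let $f^0$ be a Lipschitz bump supported on a small closed ball that is centred on $\partial\Omega$ and contained in $\{-g<X_n<0\}$. The data $f_1=f^0+f^-\circ\mathcal R$ and $f_2=f_1\circ\mathcal R$ are admissible.

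The fixed point map of [CPQ, Theorem 4.1] preserves the closed convex class $u_2=u_1\circ\mathcal R$. So there are solutions with this symmetry. Take a limit of them. We locate $S_1$ in three steps.

- Symmetry and the distance constraint exclude $S_1$ from $\{0\le X_n\le1\}$.
- Above this slab $u_1=0$ by the maximum principle. Indeed, $u_1$ is subharmonic and is bounded by the harmonic extension of $f_1|_{\partial\Omega}$, which vanishes on that part of $\partial\Omega$.
- Points of $\Omega$ with $X_n\le-g(x)$ are within distance $1$ of $\operatorname{supp}f^-\subset A_2$.

Thus $S_1\subset\mathcal L$ and $S_2\subset\mathcal R\mathcal L$. It follows that $d_1>1$ on the connected set $\mathcal L$. By $(*)$ near the bump, $S_1\ne\emptyset$. Hence $S_1=\mathcal L$ and $S_2=\mathcal R\mathcal L$.

Every point of $Z\times\{0\}$ is therefore a cusp point with a partner in $Z\times\{1\}\subset\Omega$. ∎

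These cusp points also have a partner outside $\Omega$. For $n\ge3$, the size of the cusp set far from $\partial\Omega$ remains open.

## 8. Proof of Theorem 4

Put $b=-c$. Kantorovich duality [V] gives semiconvex potentials with $F+G\ge b$. Their contact set is compact, projects onto both closed domains, and carries the optimal plan. By Proposition 3.1 it suffices to prove smoothness near each good point $x_0$ of $F$.

Since $F$ is differentiable at $x_0$, this point has a unique partner $y_0$. In case (i), the minimizing geodesic from $x_0$ to $y_0$ is also unique.

*In case (i), $y_0$ is not conjugate to $x_0$.* This refines an argument of [CMS]. Let $\zeta_0$ be the midpoint of the geodesic. The function
$$H(x,\zeta)=d^2(x,\zeta)+d^2(\zeta,y_0)\ge\tfrac12d^2(x,y_0)$$
is smooth near $(x_0,\zeta_0)$, and equality holds at that point. So $F+H$ has a minimum there.

Suppose a nonzero Jacobi field vanishes at both ends. Its midpoint value $\xi$ is nonzero and satisfies $D^2_{\zeta\zeta}H(\xi,\xi)=0$. The mixed Hessian of $H$ is invertible. So for any $R$ we can choose $v$ with $D^2_{x\zeta}H(v,\xi)=-R$.

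Since $x_0$ is good, the first-order Taylor remainder of $F$ is $o(|x-x_0|^{3/2})$. In coordinates, the increment of $F+H$ at $(x_0+t^2v,\zeta_0+t\xi)$ is therefore at most $(C-R)t^3+o(t^3)$, with $C$ independent of $R$. For large $R$ this contradicts minimality. Hence $b$ is smooth and nondegenerate near $(x_0,y_0)$.

*Localization.* In either case, restrict the plan and the contact set to $x\in U$, a small ball about $x_0$. Replace $G$ near $y_0$ by $\sup_{x\in U}(b-F)$, which agrees with $G$ at partners of points of $U$. The source density is continuous and positive, so $(x_0,y_0)$ is source-admissible.

In case (ii), an exterior ball at $y_0\in\partial\mathcal Y$ would give $e\cdot q\le C|q|^2$ with $e\ne0$. This is contrary to Proposition 4.2(c). So $y_0$ is an interior point.

Suppose $y_0$ had a second partner $x_1$. Then
$$G(y)\ge G(y_0)+\xi_1\cdot(y-y_0)-C|y-y_0|^2$$
for some $\xi_1\ne\xi_0:=D_yb(x_0,y_0)$. In case (ii) take $\xi_1=D_yb(x_1,y_0)$. In case (i) take the covector of a minimizing geodesic from $y_0$ to $x_1$. At partners of points of $U$ we also have
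$$G(y)=G(y_0)+\xi_0\cdot(y-y_0)+\psi(q)+O(|q|^2).$$
Subtracting contradicts Proposition 4.2(c) again.

Hence all partners of points near $y_0$ are near $x_0$, and the pair is target-admissible. Proposition 4.3 and (4.12) finish the proof. ∎
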